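\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\OC}{\mathcal O_{\mathbb C_p}}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\bD}{\mathbf D}
\newcommand{\bE}{\mathbf E}
\newcommand{\bH}{\mathbf H}
\newcommand{\bM}{\mathbf M}
\newcommand{\sR}{\mathsf R}
\newcommand{\MW}{{}^M\mathsf W}
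\newcommand{\Fl}{\mathcal F\ell}
\newcommand{\RG}{R\Gamma}
\newcommand{\ho}{\widehat{\otimes}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title{Integral de Rham Eichler--Shimura isomorphisms\\ for Shimura varieties.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction.}

The purpose of this article is to extend the de Rham Eichler--Shimura theory of Andreatta and Iovita \cite{AI}, in the ordinary case, to Shimura varieties of arbitrary dimension, and to make it integral.

Throughout, $p$ is an odd prime. An Eichler--Shimura morphism in families compares \'etale cohomology, with coefficients varying over weight space, to families of coherent cohomology classes. For curves and finite slope such morphisms are constructed in \cite{AIS}, \cite{CHJ}, \cite{AI} and \cite{RC}, after inverting $p$. As is pointed out in \cite{AI}, the coefficients are too large for the available integral $p$-adic Hodge theory. For ordinary families on modular curves there is a sharper statement. By Ohta's theorem \cite{Oh}, the Dieudonn\'e module of the unramified piece of $\Lambda$-adic \'etale cohomology is the module of $\Lambda$-adic cusp forms. This isomorphism interpolates the de Rham comparison isomorphisms, and it is what relates Euler systems to $p$-adic $L$-functions in \cite{KLZ}.

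In higher dimension the ordinary filtration has intermediate steps, which should correspond to higher coherent cohomology. Loeffler and Zerbes conjectured that for $\mathrm{GSp}_4$ the de Rham comparison for such a step interpolates in Hida families \cite[Conj.~24.4.1(C)]{LZ1}. Partial and meromorphic statements of this kind are proved in \cite{LZ2} and \cite{GLZ}. Hodge--Tate versions over $\C_p$ are proved in \cite{DRW} and \cite{BCGP}, and Caraiani, Newton and Rodr\'iguez Camargo have announced work comparing ordinary completed cohomology with higher Hida theory for Siegel varieties. The integral comparison of Faltings \cite{Fa}, used for instance in \cite{LS}, requires the weight to be small with respect to $p$. We prove an integral comparison for all steps of the filtration, in all degrees, with no upper bound on the weight.

More precisely, fix a PEL datum with simple factors of type A or C, unramified at $p$, and assume that $p$ splits completely in the centre of its algebra. Siegel, Hilbert and unitary Shimura varieties are examples. The group $G$ is split over $\Z_p$. Fix a neat tame level, and let $\cX/\Z_p$ be a smooth projective toroidal compactification of the moduli space of level $G(\Z_p)$, with boundary $D$ and relative dimension $d>0$. Put $\Omega^i=\Omega^i_{\cX}(\log D)$ and $\Omega^i_c=\Omega^i(-D)$. We write $S\subset X$ for the open and the compactified variety over $\Q_p$, and $S_I\subset X_I$ for those of Iwahori level.

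Let $T\subset B\subset P$ be a split maximal torus, a Borel subgroup and the parabolic of the Hodge cocharacter $\mu$, and let $M$ be the Levi of $P$. Let $\MW$ be the set of minimal length representatives of $\mathsf W_M\backslash\mathsf W$, with the Bruhat order. For a dominant weight $\lambda$ let $V_\lambda$ be a $G$-stable lattice in the irreducible representation of highest weight $\lambda$. For $w\in\MW$ let $W_{w\lambda}\subset V_\lambda$ be the saturated $M$-submodule generated by the line of weight $w\lambda$, and let $\cE_{w\lambda}$ be the associated automorphic bundle on $\cX$. With $e$ the ordinary projector, set
$$
L^j_{w,\lambda}:=e\cdot\mathrm{Im}\Bigl(H^j\bigl(\cX,\cE_{w\lambda}\otimes\Omega_c^{\ell(w)}\bigr)\lra H^j\bigl(X_I,\cE_{w\lambda}\otimes\Omega_c^{\ell(w)}\bigr)\Bigr).
$$
This is the lattice of ordinary $p$-stabilizations of integral coherent classes. For a modular curve the two sheaves that occur are $\omega^{-k}(-D)$ and $\omega^{k+2}(-D)$.

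Let $\Lambda=\Z_p[[T(\Z_p)]]$ and let $\bE$ be Hida's perfect complex of $\Lambda$-modules, whose specializations are $\bE(\lambda):=\bE\otimes^L_{\Lambda,\lambda}\Z_p=\RG_c(S_{I,\overline\Q_p},V_\lambda)^\ord$. Let $\Gamma=\mathrm{Gal}(\overline\Q_p/\Q_p)$, let $\chi$ be the cyclotomic character, and put
$$
\chi_w:=[w^{-1}\mu\circ\chi]\cdot\chi^{-\ell(w)}\colon\Gamma\lra\Lambda^\times .
$$
At $\lambda$ this specializes to $\chi^{a_w}$, where $a_w=b_w-\ell(w)$ and $b_w=\langle w\lambda,\mu\rangle$. For a representation $H$ of $\Gamma$ over an affinoid algebra put $\bD(H)=(H\ho\C_p)^\Gamma$; if $H$ is de Rham with all Hodge--Tate weights zero, this is $D_\dR(H)$. For an unramified representation over $\Z_p$ or $\Lambda$ put $\bD(H)=(H\ho W(\overline\F_p))^\Gamma$.

\begin{theorem}\label{thm:A}
The complex $\bE$ has a canonical Galois and Hecke equivariant filtration whose graded pieces are perfect complexes $\bE_w$, for $w\in\MW$. For every weight $\kappa$ with values in a reduced affinoid $\Q_p$-algebra $R$ and every $n$ there is a Hecke equivariant isomorphism, functorial in $R$,
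$$
\bD\bigl(H^n(\bE_w\otimes^L_\Lambda R)(\chi_w^{-1})\bigr)\cong\cM_w^{n-\ell(w)}(\kappa),
$$
where $\cM^j_w(\kappa)$ is the ordinary part of cuspidal higher Coleman theory, recalled in \S\ref{sec:sheaves}. At every regular dominant weight this is the isomorphism given by Faltings' de Rham comparison.
\end{theorem}

Call $\lambda$ \emph{generic} if, for all $w'<w$ in $\MW$, the integer $b_{w'}-b_w$ is not congruent modulo $p-1$ to an integer in $[-d,d]$. This depends only on the component of weight space containing $\lambda$, and it holds on a proportion of the components that tends to $1$ as $p$ grows. Call $\lambda$ \emph{torsion free} if the groups $H^j(\cX,\cE_{w\lambda}\otimes\Omega^i_c)$ are torsion free for all $w,i,j$. For modular curves every $k\ge3$ is torsion free. Our main result is:

\begin{theorem}\label{thm:B}
Assume $p>d+1$ and let $\lambda$ be any regular dominant weight.

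a) For all $w$ and $n$, the torsion free quotient of $H^n(\bE_w(\lambda))(-a_w)$ is unramified, and the de Rham comparison restricts to an isomorphism of lattices
$$
\bD\bigl(H^n(\bE_w(\lambda))(-a_w)/\mathrm{torsion}\bigr)\cong L^{n-\ell(w)}_{w,\lambda}.
$$

b) After inverting $p$, the groups $H^n(\bE_w(\lambda))$ are the graded pieces of a filtration of $H^n_c(S_{I,\overline\Q_p},V_\lambda)^\ord$. If $\lambda$ is generic or torsion free, this holds without inverting $p$, and also with coefficients modulo $p^r$.
\end{theorem}

Together the two theorems give a generalization of Ohta's theorem.

\begin{corollary}\label{cor:C}
Assume $p>d+1$. Let $\mathfrak n$ be a maximal ideal of the ordinary Hecke algebra and $\Lambda_0$ the local factor of $\Lambda$ below it. Suppose that some regular dominant weight $\lambda_0$ of $\Lambda_0$ is generic or torsion free, and that $H^n_c(S_{I,\overline\Q_p},V_{\lambda_0}/p)^\ord_{\mathfrak n}=0$ for $n\neq d$. Then $H^d(\bE)_{\mathfrak n}$ has a filtration with graded pieces $\bH_w=H^d(\bE_w)_{\mathfrak n}$, these are free over $\Lambda_0$, and $\bH_w(\chi_w^{-1})$ is unramified. The free $\Lambda_0$-modules $\bM_w:=\bD(\bH_w(\chi_w^{-1}))$ satisfy
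$$
\bM_w\otimes_{\Lambda,\kappa}R\cong\cM_w^{d-\ell(w)}(\kappa)_{\mathfrak n},\qquad
\bM_w\otimes_{\Lambda,\lambda}\Z_p\cong\bigl(L^{d-\ell(w)}_{w,\lambda}\bigr)_{\mathfrak n}
$$
for all affinoid weights $\kappa$ and all regular dominant $\lambda$, compatibly with each other and with the de Rham comparison.
\end{corollary}

The vanishing hypothesis is of the kind established in \cite{CS}. We make no claim about the torsion of coherent cohomology, nor about positive slopes. We also do not compare $\bM_w$ with the complexes built on Igusa varieties in \cite{BP2}, but Proposition \ref{prop:families} shows that $\bM_w$ contains every integral family of overconvergent classes.

The proof rests on three ideas.

\medskip
1) {\it Two lattices in an automorphic bundle.}

\medskip
An automorphic bundle has one lattice coming from $\cX$ and another coming from the Hodge--Tate period map. The distance between them grows with the weight. We show that the optimally normalized Hecke operators preserve both. The ordinary part of their cohomology is therefore concentrated near the ordinary locus, where they agree. In this way $\bE_w(\lambda)\otimes\OC$ becomes the ordinary part of the pro-\'etale cohomology of the single sheaf $\cE_{w\lambda}\otimes\hO^+$. The use of Bruhat cells and of the dynamics of $U_p$ comes from Boxer and Pilloni \cite{BP1}, as it does in \cite{RC}, \cite{DRW} and \cite{BCGP}.

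\medskip
2) {\it An error smaller than $p$.}

\medskip
For a vector bundle on the smooth model $\cX$, pro-\'etale and Hodge cohomology differ by at most $(\zeta_p-1)^d$, whatever the bundle. Two $\Z_p$-lattices that differ by less than $p$ are equal. Min \cite{Mi} used an argument of this type for constant coefficients. The first idea is what makes it apply to unbounded weights.

\medskip
3) {\it Descent of the Bruhat filtration.}

\medskip
To speak of $\Z_p$-lattices we must descend the Bruhat filtration from $\OC$ to $\Lambda$. We lift it to $\mathbb A_{\inf}$ and take Frobenius invariants, following Scholze's proof of the primitive comparison theorem \cite{S1}. The required finiteness again comes from the first idea.

\section{Preliminaries.}

We write $\simeq$ for an almost isomorphism and $v_p$ for the valuation with $v_p(p)=1$. Put $\varpi=(-p)^{1/(p-1)}$. It generates the same ideal of $\OC$ as $\zeta_p-1$, and $\Gamma$ acts on it by the Teichm\"uller character $\bar\chi$. The formal facts on ordinary parts that we need are collected in the Appendix. In this section $X$ is any smooth proper variety over $\Q_p$, with a strict normal crossings divisor $D$ and complement $j\colon S\to X$.

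\subsection{Cohomology with compact support.}\label{sec:support}

Let $S'$ be a profinite \'etale cover of $S_{\C_p}^{\rm an}$. Its Berkovich space $|S'|$ is locally compact. For a torsion \'etale sheaf $\cF$ and a locally closed $Y\subset|S'|$, let $\RG_c(Y,\cF)$ be the compactly supported cohomology of $Y$ with values in the derived direct image of $\cF$ on $|S'|$. For a $p$-adically complete torsion free sheaf put $\RG_c(Y,\cF)=R\lim_r\RG_c(Y,\cF/p^r)$.

We use the following standard properties, for torsion $\cF$ (\cite{Hu}, \cite{S4}). The complex depends only on the diamond defined by $Y$ and the restriction of $\cF$ to it. It has excision triangles, and pull-backs and traces for finite \'etale maps. It turns filtered colimits of sheaves, increasing unions of open subsets, decreasing intersections of closed subsets and limits of finite \'etale towers into colimits. Finally, a locally free $\cO^+/p^r$-module is almost overconvergent. For such a module and a quasi-compact open $Z\subset X^{\rm an}_{\C_p}$ we thus have $\RG_c(|Z\cap S|,\cF)\simeq\RG(Z,j_!\cF)$.

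\subsection{The Hodge--Tate decomposition.}\label{sec:HT}

On the pro-Kummer \'etale site of $X_{\C_p}$ put $\cI^+=\lim_r j_!(\cO^+/p^r)$. Let $\mathsf c$ be the class of the Faltings extension
$$
0\lra\hO(1)\lra\mathrm{gr}^1\cO\mathbb B^+_{\dR,\log}\lra\hO\otimes\Omega^1\lra0 .
$$
Its Koszul complex is the Higgs resolution $\hO\to\cO\C_{\log}\otimes\Omega^\bullet(-\bullet)$, and the derived direct image of $\cI^+\otimes\cO\C_{\log}$ on the \'etale site is $\cO(-D)$. See \cite[\S6]{S1}, \cite[\S\S2--3]{DLLZ} and \cite[\S3]{LLZ}. These statements are local, and they persist after a completed tensor product with an affinoid algebra $R$.

Let $Z_2\subset Z_1$ be quasi-compact opens of $X^{\rm an}$ and $Y=Z_1\setminus Z_2$. Let $\cE$ be an \'etale locally finite free $\cO_{Z_1}\ho R$-module and $\cE^+$ a bounded open lattice in $\cE\ho\hO$. We obtain a $\Gamma$-equivariant isomorphism
\begin{equation}\label{eq:HT}
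\RG_c(Y\cap S,\cE^+)[1/p]\cong\bigoplus_i\RG_Y\bigl(Z_{1,\C_p},\cE\otimes\Omega^i_c\bigr)(-i)[-i],
\end{equation}
where $\RG_Y$ is the fibre of the restriction from $Z_1$ to $Z_2$. The $i$-th summand is included by cup product with $\pm\mathsf c^i/i!$. The isomorphism commutes with pull-backs. It therefore commutes with traces along covers that are finite \'etale over $S$: pull-back to a Galois closure is injective, and it turns a trace into a sum of pull-backs. In particular (\ref{eq:HT}) commutes with Hecke operators.

\subsection{An integral estimate.}

Suppose that $(X,D)$ has a smooth proper model $\cX/\Z_p$ of relative dimension $d$, with $D$ a relative normal crossings divisor. For a vector bundle $\cE$ on $\cX$ put
$$
\mathsf K(\cE)=\RG_c(S_{\C_p},\cE\otimes\hO^+),\qquad
\mathsf H(\cE)=\bigoplus_{i=0}^d\RG(\cX,\cE\otimes\Omega^i_c)\otimes\varpi^i\OC(-i)[-i].
$$
The groups $H^n(\mathsf K(\cE)/p)$ are almost finitely generated, and almost zero for $n\notin[0,2d]$. Indeed, by Zavyalov's theorems \cite{Za} the nearby cycles of $j_!\F_p\otimes\cO^+/p$ are almost coherent and almost concentrated in degrees $[0,d]$, and almost coherent sheaves on a proper scheme have almost finitely generated cohomology.

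\begin{proposition}\label{prop:estimate}
Assume $p>d$. There are $\Gamma$-equivariant almost morphisms
$$
\mathsf a\colon\mathsf H(\cE)\lra\mathsf K(\cE),\qquad\mathsf b\colon\mathsf K(\cE)\lra\mathsf H(\cE)\otimes\varpi^{-d}\OC,
$$
whose composites in both orders are induced by $\OC\subset\varpi^{-d}\OC$. After inverting $p$, the map $\mathsf a$ is (\ref{eq:HT}), up to a sign on each summand.
\end{proposition}

\begin{proof}
Let $\nu$ be the projection from the pro-Kummer \'etale site to the \'etale site of the formal completion of $\cX_{\OC}$. Take a formal affine $\mathrm{Spf}\,A_0$ of $\cX$ with \'etale coordinates $T_1,\dots,T_d$, such that $D=\{T_1\cdots T_s=0\}$ and the other $T_k$ are units. Adjoining all roots of the $T_k$ gives a log affinoid perfectoid cover with group $\widehat\Z(1)^d$. The sections of $\cI^+$ over it are almost the completed direct sum of their isotypic components. The trivial component is $A_0(-D)\ho\OC$. The cohomology of any other component is killed by $\zeta-1$ for a root of unity $\zeta\ne1$, hence by $\varpi$. So $R^i\nu_*\cI^+\simeq0$ for $i>d$, and
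\begin{equation}\label{eq:local}
R^i\nu_*\cI^+/(\varpi\text{-torsion})\simeq\Omega^i_c\ho\OC(-i),
\end{equation}
where $d\log T_k$ corresponds to the Kummer class of $T_k$.

In the Faltings extension consider the lattice spanned by the elements $y_k=\log([T_k^\flat]/T_k)$ and by $\ker\theta/(\ker\theta)^2=\varpi^{-1}\hO^+(1)$, where $\theta\colon\mathbb A_{\inf}\to\hO^+$ is the usual map. We check that it is independent of the coordinates. By \'etaleness there is a lift $\iota\colon A_0\to\mathbb A_{\inf}/(\ker\theta)^2$ with $\iota(T_k)=[T_k^\flat]$. For $u\in A_0^\times$, Taylor's formula gives $\iota(u)-u=\sum_kT_k\partial_k(u)y_k$, while $[u^\flat]-\iota(u)\in\ker\theta$. Hence $\log([u^\flat]/u)$ lies in the lattice. This suffices, because any other coordinate is locally a unit or a unit times some $T_k$.

Thus $\mathsf c$ defines a morphism $\Omega^1\ho\varpi\OC(-1)[-1]\to R\nu_*\hO^+$, whose image in $R^1\nu_*\hO^+$ is divisible by $\varpi$. Such a morphism factors uniquely through the d\'ecalage $L\eta_\varpi R\nu_*\hO^+$ \cite[Lemma 8.16]{BMS}. The functor $L\eta_\varpi$ is lax symmetric monoidal \cite[Prop.~6.7]{BMS} and $d!$ is invertible. So the antisymmetrized cup products give a morphism
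$$
\bigoplus_i\Omega^i_c\ho\varpi^i\OC(-i)[-i]\lra L\eta_\varpi R\nu_*\cI^+ .
$$
The $i$-th cohomology sheaf of the target is $\varpi^i\OC\otimes R^i\nu_*\cI^+/(\varpi\text{-torsion})$, so by (\ref{eq:local}) this is an almost isomorphism. Finally, for a complex $K$ in degrees $[0,d]$ with torsion free $H^0$, there are natural maps $L\eta_\varpi K\to K\to L\eta_\varpi K\otimes\varpi^{-d}\OC$ whose composites in both orders are the obvious ones \cite[Lemma 6.9]{BMS}. Apply this to $\tau^{\le d}R\nu_*\cI^+$, tensor with $\cE$ and take global sections.
\end{proof}

\section{The Shimura variety setting.}

\subsection{The period map and the two lattices.}

We return to the notation of the Introduction. Let $V$ be the symplectic $\Z_p$-lattice of the datum and $A$ the universal abelian variety. Let $S_\infty\to S_{\C_p}$ be the $G(\Z_p)$-torsor of trivializations $T_pA\cong V$. The group $G(\Q_p)$ acts on it on the left. The cocharacter $\mu$ has weights $1$ and $0$ on $V$, corresponding to $\Lie A$ and $\omega_{A^\vee}$. The group $P$ is the stabilizer of the part of weight $1$, and $\mathfrak u$ denotes the Lie algebra of its unipotent radical.

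The bundle $\Lie A\oplus\omega_{A^\vee}$, extended by means of the semi-abelian scheme, defines an $M$-torsor on $\cX$. This gives a functor $W\mapsto\cE(W)$ from representations of $M$ to vector bundles, and the Kodaira--Spencer isomorphism reads $\Omega^1=\cE(\mathfrak u^*)$ \cite{La}. The sequence
$$
0\lra\Lie A\otimes\hO(1)\lra T_pA\otimes\hO\lra\omega_{A^\vee}\otimes\hO\lra0
$$
defines the period map $\pi\colon S_\infty\to\Fl=G/P$. It commutes with $G(\Q_p)$ and $\Gamma$, and it is invariant under the Hecke correspondences away from $p$.

For a representation $W$ of $P$ over $\Z_p$, let $W^\HT$ be the $\hO^+$-module obtained by pulling back the integral bundle $G\times^PW$ along $\pi$. If $W$ is a representation of $M$ on which $\mu$ has weight $b$, put $W^\dR=\cE(W)\otimes\hO^+(b)$. Then $W^\HT[1/p]=W^\dR[1/p]$, equivariantly \cite[\S2.3]{CS}. The period map and this identification extend over the toroidal boundary \cite[\S4.4]{BP1}. In particular the two lattices are commensurable.

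\begin{lemma}\label{lem:close}
Given $W$ and $\epsilon>0$, there is a neighbourhood of $\Fl(\Q_p)$ over which $p^\epsilon W^\dR\subset W^\HT\subset p^{-\epsilon}W^\dR$.
\end{lemma}

\begin{proof}
Let $\delta>0$ be small. By \cite[Lemma 3.3.8]{S2}, over a small enough neighbourhood of $\Fl(\Q_p)$ the Hasse invariant has valuation at most $\delta$. The cokernel of the integral Hodge--Tate map of the semi-abelian model is then killed by $p^{\delta/(p-1)}$ \cite[Prop.~3.2.1]{AIP}. By duality the two lattices in $\Lie A$ are equally close. So the two integral structures on the $M$-torsor differ, at each point, by an element whose elementary divisors on $V$ have valuations in $[-\delta,\delta]$. It remains to take $\delta$ small in terms of $\epsilon$ and the weights of $W$.
\end{proof}

\begin{lemma}\label{lem:norm}
Let $W$ be as above, and suppose that its weights are weights of $V_\lambda$. If $c\in\Q_p$ and $g\in G(\Q_p)$ satisfy $cgV_\lambda\subset V_\lambda$, then $cg$ preserves $W^\dR$.
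\end{lemma}

\begin{proof}
This is a bound on a map of vector bundles at finite level, so it can be checked at classical points. There $g$ is the action on Tate modules of a quasi-isogeny $f\colon A\to A'$. Let $H(A)$ be the lattice $\Lie A\oplus\omega_{A^\vee}$ given by the semi-abelian models. In integral trivializations, $f$ acts on $H$ by an element $m\in M(\C_p)$. Write $\|\cdot\|_\lambda$ for the operator norm on $V_\lambda\otimes\OC$. By the Cartan decomposition, the norm of $m$ on $W$ is at most $\|m\|_\lambda$, and $\|\cdot\|_{\lambda+\lambda'}=\|\cdot\|_\lambda\|\cdot\|_{\lambda'}$. It suffices to show that $\|m\|_\lambda\le\|g\|_\lambda$.

Let $\varepsilon$ run through the primitive idempotents of the $p$-adic completion of the order of the datum. The derived group of $G$ is a product of special linear and symplectic groups, with standard representations among the $\varepsilon V$. So a positive multiple of $\lambda$ is a sum of highest weights of representations $\wedge^k\varepsilon V$ and of characters $\det(\varepsilon V)^{\pm1}$. We must therefore prove
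\begin{equation}\label{eq:wedge}
\|\wedge^kf\|_{\varepsilon H}\le\|\wedge^kf\|_{\varepsilon T_p},\quad\text{with equality for the determinant.}
\end{equation}
After scaling, $f$ is an isogeny. Factor it by means of the lattices $T_pA'\cap p^{-s}T_pA$. The right side of (\ref{eq:wedge}) is multiplicative along this factorization, and the left side is submultiplicative. So we may assume that the kernel of $f$ is killed by $p$.

The two determinants have the same valuation. Indeed, Raynaud's uniformization filters both lattices, with graded pieces coming from a torus, an abelian scheme and a period lattice. The equality is clear for the first and last pieces, and follows from Dieudonn\'e theory for the second. As $f$ and $pf^{-1}$ are integral, the valuations of the elementary divisors lie in $[0,1]$ on $\varepsilon H$ and in $\{0,1\}$ on $\varepsilon T_p$. They have the same sum. Hence the sum of the $k$ smallest is at least as large on $\varepsilon H$ as on $\varepsilon T_p$, which is (\ref{eq:wedge}).
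\end{proof}

\subsection{The $U$-correspondence.}

Let $B^-=TN^-$ be the Borel opposite to $B=TN^+$. Put $B_0=B^-(\Z_p)$, let $I_m\subset G(\Z_p)$ be the preimage of $B^-(\Z/p^m)$, and let $I=I_1$. Fix a strictly dominant cocharacter $\tau$ and put $t=\tau(p)^{-1}$. Conjugation by $t$ contracts $N^-$ and expands $N^+$.

We let $B_0$ act on $\Lambda$-modules through $T(\Z_p)$, and $t$ act trivially on them. We write $\lambda$ for the $\Lambda$-module $\Z_p$ defined by a weight $\lambda$. On $V_\lambda$, and on all sheaves made from its subquotients, we let $t$ act by $\lambda(t)^{-1}t$. This preserves $V_\lambda$, and modulo $p$ it is the projector onto the highest weight line. It preserves $W^\HT$ for every torsion free $P$-subquotient $W$ of $V_\lambda$. By Lemma \ref{lem:norm} it also preserves $W_{w\lambda}^\dR$.

Let $H$ be $I_m$ or $B_0$. For an $H$-stable locally closed $Y\subset|\Fl|$ we abbreviate $\RG_c(\pi^{-1}(Y)/H,\cF)$ to $\RG_c(Y/H,\cF)$. Suppose that $Y=O\cap Z$ inside some $t$-invariant open set, where $O$ is open with $tO\subset O$ and $Z$ is closed with $t^{-1}Z\subset Z$. The operator $U$ on $\RG_c(Y/H,\cF)$ is defined as follows: pull back to $(Y\cap t^{-1}Y)/(H\cap t^{-1}Ht)$, apply $t$, extend by zero and take the trace. It is functorial in $O$ and $Z$. It is also compatible with change of $H$, since the trace is always indexed by $N^-(\Z_p)/tN^-(\Z_p)t^{-1}$. For a complex $K$ with an operator $U$ we put
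$$
K^\circ:=R\lim_r\,(K/p^r)[U^{-1}].
$$

For $w\in\MW$ let $x_w=w^{-1}P$ and $C_w=B^-x_w$. The cell $C_w$ is an affine space of codimension $\ell(w)$, which $t$ contracts to $x_w$. Its closure is the union of the $C_{w'}$ with $w'\ge w$. Let $J\subset\MW$ be either a singleton or a lower set, that is, a set containing $w'$ whenever it contains some $w\ge w'$. Put $C_J=\bigcup_{w\in J}C_w$, which is open if $J$ is a lower set, and
$$
\sR_J(\cF):=\RG_c(C_J/B_0,\cF)^\circ .
$$

\begin{lemma}\label{lem:shrink}
i) Let $Y_m=O\cap Z_m$ be $I_m$-stable sets as above, with $t^{-1}Z_m\subset Z_{m+1}\subset Z_m$. Then $\RG_c(Y_m/I_m,\cF)^\circ\cong\RG_c\bigl((\bigcap_kY_k)/B_0,\cF\bigr)^\circ$.

ii) Let $Y\subset C_w$ be a $B_0$-stable open neighbourhood of $x_w$ with $tY\subset Y$. Then $\RG_c(Y/B_0,\cF)^\circ\cong\sR_w(\cF)$.
\end{lemma}

\begin{proof}
We may assume that $\cF$ is torsion. In i), the pull-back in the definition of $U$ factors through $Y_{m+1}/I_{m+1}$. This gives a map in the direction opposite to restriction, and both composites are $U$. So the restriction maps become isomorphisms when $U$ is inverted, and we pass to the colimit. In ii), $C_w$ is the increasing union of the open sets $t^{-k}Y$, and $U$ maps the cohomology of $t^{-k-1}Y$ to that of $t^{-k}Y$. We conclude in the same way.
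\end{proof}

In ii) we may take for $Y$ the set of points at distance less than $p^{-k}$ from $C_w(\Z_p)$, for any $k\ge0$. We call these the \emph{small neighbourhoods}.

From now on $\lambda$ is regular and dominant. The next lemma is Hida's argument for removing $p$ from the level.

\begin{lemma}\label{lem:level}
Let $\cF$ be $V_\lambda$ or $W^\dR_{w\lambda}$, and let $\mathrm{res}$ be the pull-back from $S$ to $S_I$. There are $\Gamma$-equivariant maps $\beta\colon\RG_c(S_{I,\C_p},\cF)\to\RG_c(S_{\C_p},\cF)$ and $U'$ such that $U\circ\mathrm{res}\circ\beta=U^2+pU'$.
\end{lemma}

\begin{proof}
Take $\beta=\lambda(t)^{-1}[G(\Z_p)tI]$. We have $G(\Z_p)=\coprod_{\sigma\in\mathsf W}I\sigma N^+(\Z_p)$ and $t^{-1}N^+(\Z_p)t\subset I$. Hence $\mathrm{res}\circ\beta=\lambda(t)^{-1}\sum_\sigma[I\sigma tI]$. The term $\sigma=1$ is $U$. For $\sigma\ne1$, the product $[ItI][I\sigma tI]$ is a sum of double cosets $[IgI]$ with $g\in tI\sigma t$. As $\lambda$ is regular, $\sigma$ moves the highest weight line to a lower weight, and modulo $p$ the group $I$ does not raise weights. So $\lambda(t)^{-2}g$ is divisible by $p$ on $V_\lambda$. By Lemma \ref{lem:norm} it is also divisible by $p$ on $W^\dR_{w\lambda}$.
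\end{proof}

\subsection{A comparison result on the Bruhat cells.}

Let $Q_w\subset V_\lambda$ be the saturated $P$-submodule generated by the line of weight $w\lambda$. Its quotient by the part on which $\mu$ has weight $>b_w$ is $W_{w\lambda}$. Let $w'\in\MW$. As $\lambda$ is regular, $w'\lambda$ is a weight of $W_{w\lambda}$ only if $w'=w$, and it is a weight of the Demazure module $Q_w$ only if $w'\le w$ \cite[Thm.~2.9]{BGG}.

\begin{proposition}\label{prop:cells}
Let $W$ be $V_\lambda$, $Q_w$ or $W_{w\lambda}$. If $w'\lambda$ is not a weight of $W$, then $\sR_{w'}(W^\HT)=0$. Otherwise the $B^-$-equivariant projection $V_\lambda\to\lambda$ induces an isomorphism $\sR_{w'}(W^\HT)\cong\sR_{w'}(\lambda\otimes\hO^+)$. Moreover
\begin{equation}\label{eq:global}
\RG_c(S_{I,\C_p},W^\dR_{w\lambda})^\circ\simeq\RG_c(S_{I,\C_p},W^\HT_{w\lambda})^\circ\cong\sR_w(\lambda\otimes\hO^+).
\end{equation}
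\end{proposition}

\begin{proof}
Over $\Z_p$ the cell $C_{w'}$ is a homogeneous space under $B^-$. The fibre of $G\times^PW$ at $x_{w'}$ has a filtration, stable under the stabilizer of this point in $B^-$, whose graded pieces are the characters $\eta=w'^{-1}\eta_0$ for $\eta_0$ a weight of $W$. These characters extend to $B^-$. So over a small neighbourhood $W^\HT$ has an equivariant filtration with graded pieces $\eta\otimes\hO^+$. On such a piece the action of $t$ is multiplied by $\eta(t)/\lambda(t)$, which is divisible by $p$ unless $\eta=\lambda$. The pieces with $\eta\ne\lambda$ are therefore killed by $(\cdot)^\circ$. The weight $\lambda$ occurs at most once, and then as the stated quotient. The first two claims follow from Lemma \ref{lem:shrink} ii).

The second isomorphism of (\ref{eq:global}) follows by excision and Lemma \ref{lem:shrink} i). For the first, note that $W^\dR_{w\lambda}\cap W^\HT_{w\lambda}$ is stable under $t$. Let $\cF$ be the quotient of either lattice by this intersection. For every $\epsilon>0$, Lemma \ref{lem:close} shows that $p^\epsilon$ kills $\cF$ over some small neighbourhood in each cell. By Lemma \ref{lem:shrink} ii) all the $\sR_{w'}(\cF)$ are almost zero. Hence so is $\RG_c(S_{I,\C_p},\cF)^\circ$.
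\end{proof}

\section{The $\Lambda$-adic filtration.}

Let $z=[p^\flat]\in A_{\inf}$. Almost mathematics over $A_{\inf}$ refers to the roots of $z$. For a finite $\Lambda$-module $F$ put
$$
K_J(F):=R\lim_s\sR_J\bigl(F\otimes\mathbb A_{\inf}/z^s\bigr),\qquad
E_J(F):=\mathrm{fibre}\bigl(\varphi-1\colon K_J(F)[1/z]\to K_J(F)[1/z]\bigr).
$$
Here the Frobenius $\varphi$ is an automorphism of $K_J(F)$. It commutes with $\Lambda$, $\Gamma$ and the Hecke operators. Both constructions take short exact sequences in $F$, and excision sequences in $J$, to exact triangles.

\begin{proposition}\label{prop:descent}
The groups $H^n(E_J(F))$ are finite, they vanish for $n\notin[0,2d]$, and there are natural almost isomorphisms
$$
H^n(E_J(F))\otimes\OC\simeq H^n\bigl(\sR_J(F\otimes\cO^+)\bigr).
$$
\end{proposition}

\begin{proof}
Consider $A_{\inf}$-modules $H$ with a bijective semilinear $\varphi$ such that $H[1/z]$ has finite length over $W(\C_p^\flat)$. As $\C_p^\flat$ is algebraically closed, $\varphi-1$ is surjective on $H[1/z]$, its kernel $H_0$ is finite, and $H[1/z]=H_0\otimes W(\C_p^\flat)$. Call $H$ \emph{constant} if $H\to H[1/z]$ induces $H\simeq H_0\otimes A_{\inf}$.

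Constant modules are stable under kernels and cokernels, since $A_{\inf}$ is flat over $\Z_p$. They are also stable under extensions. Indeed, an extension is almost $z$-torsion free, and its image in $H[1/z]$ lies between $z^kH_0\otimes A_{\inf}$ and $z^{-k}H_0\otimes A_{\inf}$ for some $k$. Applying powers of $\varphi^{-1}$ replaces $k$ by arbitrarily small numbers.

We claim that all $H^n(K_J(F))$ are constant. By d\'evissage we may take $J=\{w\}$ and $F$ simple. As $T$ is split, $F=\lambda/p$ for some regular dominant $\lambda$. Put $H_s=H^n(\sR_w(F\otimes\mathbb A_{\inf}/z^s))$. By (\ref{eq:global}), $H_1\simeq H^n_c(S_{I,\C_p},W^\dR_{w\lambda}/p)[U^{-1}]$. By Lemma \ref{lem:level}, the image of $U^2$ on $H^n_c(S_{I,\C_p},W^\dR_{w\lambda}/p)$ is a subquotient of $H^n(\mathsf K(\cE_{w\lambda})/p)$. So by Lemma \ref{lem:finite}, $H_1$ is almost finitely generated, and it is almost zero for $n\notin[0,2d]$.

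The $H_s$ are modules over $\cO_{\C_p^\flat}/z^s$. They come with reduction maps and with maps induced by multiplication by $z$, such that $H_1\to H_{s+1}\to H_s$ is exact. They also come with compatible semilinear isomorphisms $\varphi\colon H_s\cong H_{ps}$. By \cite[Lemma 2.12]{S1}, such a system with $H_1$ almost finitely generated is almost isomorphic to $(\cO_{\C_p^\flat}/z^s)^h$ for some $h$, with the obvious transition maps and Frobenius. Passing to the limit proves the claim.

Thus $H^n(K_J(F))\simeq H^n(E_J(F))\otimes A_{\inf}$. A generator $\xi$ of $\ker\theta$ acts injectively on the right side, and $K_J(F)/\xi=\sR_J(F\otimes\cO^+)$. The proposition follows.
\end{proof}

The action of $\Gamma$ on $H^n(E_J(F))$ is continuous, because its action on $H^n(\sR_J(F\otimes\cO^+))$ has open stabilizers. Let $\mathfrak r$ be the radical of $\Lambda$ and define
$$
\bE_J:=R\lim_kE_J(\Lambda/\mathfrak r^k).
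$$
By the Artin--Rees lemma, $F\mapsto R\lim_kE_J(F/\mathfrak r^kF)$ is exact on finitely generated $\Lambda$-modules. These have finite projective resolutions, so $\bE_J\otimes^L_\Lambda F=E_J(F)$ for finite $F$. The complex $\bE_J$ is derived complete and perfect modulo $\mathfrak r$, hence perfect.

Take $J=\MW$. The primitive comparison theorem \cite[Thm.~3.13]{S3} states that $H^n_c(\mathbb L)\otimes\OC/p\simeq H^n_c(\mathbb L\otimes\cO^+/p)$ for $\F_p$-local systems $\mathbb L$ at finite level. It gives $E_J(F)=\RG_c(\Fl/B_0,F)^\circ$. By Lemma \ref{lem:shrink} i) this is ordinary \'etale cohomology of any sufficiently deep level $I_m$. So $\bE_J$ is Hida's complex $\bE$. The $\bE_J$, for $J$ a lower set, form the filtration of Theorem \ref{thm:A}, with graded pieces $\bE_w$.

Let $\kappa$ be a weight with values in a reduced affinoid algebra $R$, and let $R^+$ be the noetherian ring of power bounded elements. Then $R^+/p^r$ is a union of finite $\Lambda$-modules. The cohomology of $\bE_J\otimes^LR^+$ has bounded $p$-power torsion. Taking a colimit and then a limit in Proposition \ref{prop:descent}, we get
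\begin{equation}\label{eq:R}
H^n(\bE_J\otimes^L_\Lambda R^+)\ho\OC\simeq H^n\bigl(\sR_J(R^+\ho\hO^+)\bigr).
\end{equation}

\begin{lemma}\label{lem:degenerate}
Let $F$ be a $\Lambda$-algebra. Suppose that for all $n$ and all $w'<w$ there is no nonzero $F[\Gamma]$-linear map $H^n(\bE_w\otimes^LF)\to H^{n+1}(\bE_{w'}\otimes^LF)$. Then the $H^n(\bE_J\otimes^LF)$, for $J$ a lower set, form a filtration of $H^n(\bE\otimes^LF)$ with graded pieces $H^n(\bE_w\otimes^LF)$.
\end{lemma}

\begin{proof}
We show by induction on $J$ that the boundary maps vanish. Let $w$ be maximal in $J$. The boundary map from $H^n(\bE_w\otimes^LF)$ to $H^{n+1}(\bE_{J\setminus\{w\}}\otimes^LF)$ factors through the group attached to the lower set $\{w'<w\}$. By induction that group is an iterated extension of the $H^{n+1}(\bE_{w'}\otimes^LF)$. So the boundary map is zero.
\end{proof}

\section{The Hodge--Tate Eichler--Shimura isomorphism.}

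Over $\C_p$ the result of this section is close to those of \cite{DRW} and \cite[\S4]{BCGP}. We give a direct proof, because we need it for the complexes $\bE_w$.

\subsection{The sheaves $\omega^\kappa$.}\label{sec:sheaves}

Fix $w$ and $\kappa$. Let $B_w$ be the Borel subgroup of $w^{-1}Pw$ that meets $w^{-1}Mw$ in the same subgroup as $B^-$ does. The fibre product $S_\infty\times_{\Fl}G/B_w$ is the pull-back of the flag bundle $\widetilde X\to X$ of the $M$-torsor. We use for subsets of $G/B_w$ the notation introduced for subsets of $\Fl$. Lemma \ref{lem:shrink} i) holds for them with the same proof.

The big cell of $G/B_w$ is $N'\times N''$, where $N'$ and $N''$ are generated by the negative, respectively positive, root subgroups not contained in $B_w$. The factor $N'$ is the $B^-$-orbit of the base point, and it maps isomorphically onto $C_w$. Using root coordinates $y'$, $y''$, define
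$$
Z_m=\{|y'|\le1,\ |y''|\le|p|^m\},\qquad Y_m=\{y\in Z_m:\ y'\text{ has }\F_p\text{-rational reduction}\}.
$$
Both sets are $I_m$-stable, and $Z_m$ and $Z_m\setminus Y_m$ are quasi-compact opens defined over $\Q_p$. The sets $Y_m$ satisfy the hypotheses of Lemma \ref{lem:shrink} i). Their intersection is a small neighbourhood in $N'\cong C_w$.

The big cell trivializes the tautological $T$-torsor over $G/B_w$. In this trivialization the automorphy factor of $k\in I_m$ on $Z_m$ is congruent modulo $p^m$ to the torus part of $k$. So it lies in the group $T_m$ of points of $T$ congruent modulo $p^m$ to a point of $T(\Z_p)$. For $m$ large $\kappa$ extends analytically to $T_m$. It then defines an invertible $R^+\ho\hO^+$-module $\cL^+_\kappa$ over $Z_m/I_m$. We let $t$ act on it by the identity in this trivialization. Over $N'\cap Z_m$ it is the sheaf $R^+\ho\hO^+$ of (\ref{eq:R}).

The pull-back of the tautological torsor is the automorphic $T$-torsor on $\widetilde X$, twisted by $\Z_p(1)$ through $w^{-1}\mu$. Our reduction to $T_m$ is an open subspace stable under $I_m$, $\Gamma$ and $T(\Z_p)$. It therefore descends to an \'etale $T_m$-torsor at level $I_m$ over $\Q_p$, as in \cite[\S4.6]{BP1}. Pushing out by $\kappa$ gives an invertible $\cO\ho R$-module $\omega^\kappa$ with
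$$
\cL_\kappa^+[1/p]=\omega^\kappa\ho\hO(\chi_w\chi^{\ell(w)}).
$$

Let $\rho$ be half the sum of the positive roots and $\eta_w=\rho-w^{-1}\rho$. Define, over $\Q_p$,
$$
\cC(\kappa):=\RG_{Y_m/I_m}\bigl(Z_m/I_m,\omega^{\kappa+\eta_w}(-D)\bigr),\qquad\cM^j_w(\kappa):=H^j(\cC(\kappa))^\ord,
$$
where the spaces now include the toroidal boundary. The operator $U$ on $\cC(\kappa)$ is by definition $\eta_w(t)$ times the one just described. This is the cuspidal higher Coleman complex of \cite[\S6]{BP1}, written on the flag bundle. Only the present definition will be used.

\subsection{The comparison.}

\begin{theorem}\label{thm:HT}
The $R$-module $\cM^j_w(\kappa)$ is finite, and there is a Galois and Hecke equivariant isomorphism, functorial in $R$ and compatible with increasing $m$,
$$
H^n(\bE_w\otimes^L_\Lambda R)\ho\C_p\cong\cM_w^{n-\ell(w)}(\kappa)\ho\C_p(\chi_w).
$$
If for all $w'<w$ the weights of $\chi_{w'}$ and $\chi_w$ differ by a unit of $R$, then the $H^n(\bE_w\otimes^LR)$ are the graded pieces of a filtration of $H^n(\bE\otimes^LR)$. This condition holds near every dominant weight.
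\end{theorem}

\begin{proof}
{\bf Step 1.} Put $K(\kappa)=\RG_c(Y_m/I_m,\cL^+_\kappa)$. By Lemma \ref{lem:shrink}, $K(\kappa)^\circ\cong\sR_w(R^+\ho\hO^+)$. By (\ref{eq:R}) and Lemma \ref{lem:ord}, the module $H^n(K(\kappa))[1/p]$ decomposes, with ordinary part $H^n(\bE_w\otimes^LR)\ho\C_p$.

\medskip\noindent
{\bf Step 2.} The logarithmic cotangent bundle of $\widetilde X$ is an extension of the relative cotangent bundle by $\cE(\mathfrak u^*)$. It therefore has a Hecke equivariant filtration by line bundles $\omega^\eta$. Here $\eta$ runs through the negative roots of $w^{-1}Mw$ and the roots $-w^{-1}\alpha$, for $\alpha$ a root of $\mathfrak u$. Exactly $\ell(w)$ of these are positive, and their sum is $\eta_w$.

Consequently the exterior algebra has a filtration by line bundles $\omega^\eta$ with the following property. The weight $\eta_w$ occurs once, in degree $\ell(w)$, and every other piece has $\delta(\eta):=\langle\eta_w-\eta,\tau\rangle\ge1$. The natural action of $t$ on $\omega^\eta$ is $\eta(t)$ times the action by the identity in our trivialization.

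Let $\kappa'\in\kappa+X^*(T)$. By (\ref{eq:HT}), $K(\kappa')[1/p]$ is an iterated extension of shifts and twists of the complexes $\cC(\kappa'+\eta-\eta_w)_{\C_p}$, and its operator $U$ induces $p^{\delta(\eta)}U$ on them. The \emph{main piece}, for $\eta=\eta_w$, is $\cC(\kappa')_{\C_p}(\chi_w)[-\ell(w)]$. The piece coming from differentials of degree $0$ is a direct summand.

\medskip\noindent
{\bf Step 3.} For $s\ge1$ consider the following statement $(*_s)$: the operator $q(p^sU)$ is invertible on $\cC(\kappa')_{\C_p}$ for all $\kappa'\in\kappa+X^*(T)$ and all polynomials $q$ over $R^+$ with $q(0)=1$. Clearly $(*_s)$ implies $(*_{s+1})$.

The complex $K(\kappa')$ is derived $p$-complete, so $q(p^sU)$ is invertible on it for all $s\ge1$. Applying this to the direct summand of degree $0$ proves $(*_{\delta(0)+1})$. Now suppose that $(*_{s+1})$ holds, with $s\ge1$. Then $q(p^sU)$ is invertible on $K(\kappa')[1/p]$ and on all its pieces other than the main one. So it is invertible on the main piece, which is $(*_s)$. By descending induction $(*_1)$ holds.

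It follows that every $q(U)$ is invertible on all pieces of $K(\kappa)[1/p]$ other than the main one. By Lemma \ref{lem:ord} a), the module $H^{n-\ell(w)}(\cC(\kappa)_{\C_p})(\chi_w)$ decomposes, and it has the same ordinary part as $H^n(K(\kappa))[1/p]$.

\medskip\noindent
{\bf Step 4.} We descend to $\Q_p$. As $\Q_p$ is a topological direct summand of $\C_p$, the module $H^j(\cC(\kappa))$ also decomposes. Both ordinary parts are the cokernel of $q(U)$, for one suitable $q$. Using \v Cech cocycles we can thus write them as $\mathrm{coker}f$ and $\mathrm{coker}(f\ho\C_p)$, for a continuous map $f$ of Banach spaces. The second cokernel is finite over $R\ho\C_p$, so $f\ho\C_p$ has closed image by the open mapping theorem. The same then holds for its direct summand $f$. Hence $H^j(\cC(\kappa)_{\C_p})^\ord=\cM^j_w(\kappa)\ho\C_p$. This module is generated by finitely many elements of $\cM^j_w(\kappa)$, and these generate $\cM^j_w(\kappa)$ over $R$. This proves the first statement.

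The second follows from Lemma \ref{lem:degenerate}. Indeed, by Tate's theorem a $\Gamma$-equivariant map between the pieces for $w$ and $w'$ vanishes in every quotient of finite length of its target. At a dominant weight, $w'<w$ gives $b_{w'}\ge b_w$ and $\ell(w')<\ell(w)$, so $a_{w'}>a_w$.
\end{proof}

Twisting by $\chi_w^{-1}$ and taking invariants gives the isomorphism of Theorem \ref{thm:A}. Its compatibility with the de Rham comparison is proved next.

\section{The de Rham comparison.}

In this section $\lambda$ is regular and dominant, and $j=n-\ell(w)$.

\subsection{Classical weights.}

The relative Hodge--Tate comparison for $A$ respects the tensors and the Hodge--Tate filtration (\cite[\S2]{CS}, and \cite{DLLZ} at the boundary). For a representation $W$ of $P$ it therefore gives a functorial isomorphism $W^\HT\otimes\cO\C_{\log}\cong\cE(W)\otimes\cO\C_{\log}$, up to Tate twists, where the Higgs field on $\cE(W)$ is the action of $\mathfrak u$. By \S\ref{sec:HT} we get, again omitting twists,
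\begin{equation}\label{eq:Higgs}
\RG_c(S_{I,\C_p},W^\HT)[1/p]\cong\RG\bigl(X_{I,\C_p},\cE(W\otimes\wedge^\bullet\mathfrak u^*)(-D)\bigr).
\end{equation}
For $W=V_\lambda$ this is the graded form of the de Rham comparison isomorphism \cite[\S3]{LLZ}.

Let $W_{w\cdot\lambda}$ be the irreducible summand of highest weight $w(\lambda+\rho)-\rho$ in $W_{w\lambda}\otimes\wedge^{\ell(w)}\mathfrak u^*[1/p]$. By Kostant's theorem it consists of cocycles, and the sum of these summands is the cohomology of $V_\lambda\otimes\wedge^\bullet\mathfrak u^*[1/p]$. This gives Faltings' decomposition (\cite[Ch.~VI]{FC}, \cite{LLZ})
\begin{equation}\label{eq:Faltings}
H^n_c(S_{I,\C_p},V_\lambda)\otimes\C_p\cong\bigoplus_wH^{n-\ell(w)}\bigl(X_I,\cE(W_{w\cdot\lambda})(-D)\bigr)\otimes\C_p(a_w).
\end{equation}

On the other hand, (\ref{eq:global}), (\ref{eq:R}) and Lemma \ref{lem:ord} give
\begin{equation}\label{eq:key}
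H^n(\bE_w(\lambda))\otimes\OC\simeq H^n_c(S_{I,\C_p},W^\dR_{w\lambda})^\ord,
\end{equation}
and likewise modulo $p^r$. We invert $p$ and apply (\ref{eq:HT}). By Theorem \ref{thm:HT} the left side is a sum of copies of $\C_p(a_w)$, so only the summand $i=\ell(w)$ contributes. We obtain
$$
\Psi\colon H^n(\bE_w(\lambda))(-a_w)\otimes\C_p\cong H^j\bigl(X_I,\cE_{w\lambda}\otimes\Omega_c^{\ell(w)}\bigr)^\ord\otimes\C_p .
$$

\begin{proposition}\label{prop:classical}
The target of $\Psi$ equals its summand $H^j(X_I,\cE(W_{w\cdot\lambda})(-D))^\ord\otimes\C_p$, and $\Psi$ is the map induced by (\ref{eq:Faltings}) on the graded piece indexed by $w$. The classicality map, defined in the proof, is an isomorphism $H^j(X_I,\cE(W_{w\cdot\lambda})(-D))^\ord\cong\cM^j_w(\lambda)$, and it takes $\Psi$ to the isomorphism of Theorem \ref{thm:HT}.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:HT} the $H^n(\bE_w(\lambda))[1/p]$ are the graded pieces of $H^n(\bE(\lambda))[1/p]$. Comparing dimensions with the ordinary part of (\ref{eq:Faltings}) proves the first claim.

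Let $x$ be an ordinary class with coefficients in $\cE(W_{w\cdot\lambda})(-D)$. The summand $W_{w\cdot\lambda}$ consists of cocycles of the subcomplex $Q_w\otimes\wedge^\bullet\mathfrak u^*[1/p]$. So $x$ defines, by (\ref{eq:Higgs}), a class $\tilde x\in H^n_c(S_{I,\C_p},Q_w^\HT)[1/p]$. Under $Q_w\to V_\lambda$ it maps to the class attached to $x$ by (\ref{eq:Faltings}). Under $Q_w\to W_{w\lambda}$ it maps to $\Psi^{-1}(x)$. By Proposition \ref{prop:cells}, only the cells $C_{w'}$ with $w'\le w$ contribute to $\RG_c(S_{I,\C_p},Q_w^\HT)^\circ$. So the first image lies in the step of the filtration indexed by $\{w'\le w\}$. On $C_w$ the two maps become equal after projecting to $\lambda$. Hence the first image reduces to the second in the graded piece.

For the last claim, let $\cT_m\subset\Fl$ be the quasi-compact open of points congruent modulo $p^m$ to a point of $\overline C_w$. It is the orbit of $\overline C_w$ under the ball of radius $|p|^m$ in $N^+$, so $t^{-1}\cT_m\subset\cT_{m+1}$. The image $Y'_m$ of $Y_m$ in $\Fl$ is the open subset of $|\cT_m|$ of points reducing to $C_w(\F_p)$. With $W=W_{w\lambda}$ we have maps
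$$
\RG_c(\Fl/I,W^\HT)\to\RG_c(\cT_m/I_m,W^\HT)\leftarrow\RG_c(Y'_m/I_m,W^\HT)\to\RG_c(Y_m/I_m,\cL_\lambda^+).
$$
They are restriction, extension by zero, and pull-back followed by projection to the highest weight line bundle. By Lemma \ref{lem:shrink} and Proposition \ref{prop:cells} they become isomorphisms after applying $(\cdot)^\circ$, compatibly with the identifications with $\sR_w(\lambda\otimes\hO^+)$. All the sets involved are differences of quasi-compact opens. So under (\ref{eq:HT}) these maps correspond to the same operations on coherent cohomology. The classicality map is by definition their composite on ordinary parts in degree $i=\ell(w)$, followed by projection to the main piece. The claim follows.
\end{proof}

This completes the proof of Theorem \ref{thm:A}.

\subsection{Proof of Theorem \ref{thm:B}.}

We now assume $p>d+1$, so that $v_p(\varpi^d)<1$.

\medskip\noindent
{\bf Step 1.} By Lemma \ref{lem:level}, the endomorphism of the ordinary part induced by $U\circ\mathrm{res}\circ\beta$ is congruent to $U^2$ modulo $p$, hence invertible. With (\ref{eq:key}) this shows that
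\begin{equation}\label{eq:retract}
e\circ\mathrm{res}\colon H^n(\mathsf K(\cE_{w\lambda}))(b_w)\lra H^n(\bE_w(\lambda))\otimes\OC
\end{equation}
has a $\Gamma$-equivariant almost section. The same holds modulo $p^r$.

In the same way, $H^n(\bE(\lambda))$ is a quotient of $H^n_c(S_{\C_p},V_\lambda)$. After inverting $p$, the latter is a summand of a Tate twist of the compactly supported cohomology of a power of $A$. That variety has a smooth compactification over $\Z_p$ with relative normal crossings boundary \cite{La}, so its cohomology is crystalline \cite[Thm.~5.3]{Fa}. Let $H$ be the torsion free quotient of $H^n(\bE_w(\lambda))(-a_w)$. By Theorem \ref{thm:HT}, $H[1/p]$ is a subquotient of a crystalline representation and all its Hodge--Tate weights are zero. Hence $H$ is unramified, and $H\otimes\OC=\bD(H)\otimes\OC$.

\medskip\noindent
{\bf Step 2.} Let $L_i$ be the torsion free quotient of $H^{n-i}(\cX,\cE_{w\lambda}\otimes\Omega^i_c)$. By Proposition \ref{prop:estimate}, the image of $H^n(\mathsf K(\cE_{w\lambda}))$ in its rationalization lies almost between $\bigoplus_i\varpi^iL_i\otimes\OC(-i)$ and $\bigoplus_i\varpi^{i-d}L_i\otimes\OC(-i)$. We apply the almost surjective map (\ref{eq:retract}) and then $\Psi$. The summands with $i\ne\ell(w)$ are killed, and $L_{\ell(w)}$ is mapped onto $L^j_{w,\lambda}$. So we have almost inclusions
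$$
\varpi^{\ell(w)}L^j_{w,\lambda}\otimes\OC\subset\Psi(\bD(H))\otimes\OC\subset\varpi^{\ell(w)-d}L^j_{w,\lambda}\otimes\OC .
$$
As $\Psi$ is $\Gamma$-equivariant, $L^j_{w,\lambda}$ and $\Psi(\bD(H))$ are $\Z_p$-lattices in the same $\Q_p$-vector space. A matrix carrying a basis of one to a basis of the other, and its inverse, have entries in $\Q_p$ of valuation at least $-d/(p-1)>-1$. So these entries are integral and the lattices are equal. With Proposition \ref{prop:classical} this proves a).

\medskip\noindent
{\bf Step 3.} The rational part of b) is contained in Theorem \ref{thm:HT}. Suppose that $\lambda$ is torsion free. Then $\mathsf b$ kills the torsion of $H^n(\mathsf K(\cE_{w\lambda}))$, so $\varpi^d$ almost kills it. By Step 1, $\varpi^d$ almost kills the torsion of $H^n(\bE_w(\lambda))\otimes\OC$. Since $v_p(\varpi^d)<1$, the group $H^n(\bE_w(\lambda))$ is torsion free. As $a_{w'}>a_w$ for $w'<w$, Lemma \ref{lem:degenerate} applies over $\Z_p$. All the groups involved are torsion free, so the statement modulo $p^r$ follows by reduction.

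\medskip\noindent
{\bf Step 4.} Suppose that $\lambda$ is generic. This forces $p-1\ge2d+2$. It suffices to verify the hypothesis of Lemma \ref{lem:degenerate} modulo every $p^r$, since we can then pass to the limit. Suppose that for some $w'<w$ there is a nonzero equivariant map
$$
\phi\colon H^n(\bE_w(\lambda)/p^r)\lra H^{n+1}(\bE_{w'}(\lambda)/p^r).
$$
Multiplying by a power of $p$, we may assume $p\phi=0$.

Compose the maps of Proposition \ref{prop:estimate} with (\ref{eq:retract}) and its section, and trivialize each $\varpi^i\OC$ by $\varpi^i$. We get almost maps $\mathsf a_w$ and $\mathsf b_w$ between $N_w\otimes\OC$ and $H^n(\bE_w(\lambda)/p^r)\otimes\OC$, with $\mathsf a_w\mathsf b_w=\varpi^d$. Here $N_w$ is the finite group $\bigoplus_iH^{n-i}(\cX,\cE_{w\lambda}\otimes\Omega^i_c/p^r)$. The group $\Gamma$ acts on its summands by characters. Modulo $p$ they all equal $\bar\chi^{b_w}$ in the source of $\mathsf a_w$, and $\bar\chi^{b_w-d}$ in the target of $\mathsf b_w$. We have the same for $w'$ in degree $n+1$.

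The composite $x=\mathsf b_{w'}\phi\,\mathsf a_w$ is an almost element of $\mathrm{Hom}(N_w,N_{w'})[p]\otimes\OC/p$. It satisfies $\mathsf a_{w'}x\,\mathsf b_w=\varpi^{2d}\phi$, and the annihilator of $\phi\otimes1$ is exactly $p\OC$. So one of the coordinates of $x$ has valuation at most $2d/(p-1)$. For any small $\epsilon>0$ this gives $x_0\in\OC$ with
$$
v_p(x_0)\le\frac{2d}{p-1},\qquad\sigma(x_0)\equiv\bar\chi(\sigma)^kx_0\pmod{p^{1-\epsilon}}\quad\text{for all }\sigma\in\Gamma,
$$
where $k=b_w-b_{w'}+d$. Put $y=\varpi^{-k}x_0$. For all $\sigma$ we have
$$
v_p(\sigma y-y)\ge v_p(y)+\frac2{p-1}-\epsilon>v_p(y)+\frac p{(p-1)^2}.
$$
Ax's theorem \cite{Ax} states that if $v_p(\sigma y-y)\ge c$ for all $\sigma$, then $v_p(y-y_0)\ge c-p/(p-1)^2$ for some $y_0\in\Q_p$. Hence $v_p(y)=v_p(y_0)$ is an integer. So $k$ is congruent modulo $p-1$ to $(p-1)v_p(x_0)\in[0,2d]$. This contradicts genericity, and the theorem is proved. \qed

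\subsection{The $\Lambda$-adic isomorphism.}

\begin{proof}[Proof of Corollary \ref{cor:C}]
The Hecke algebra, generated by $U$ and the unramified operators, acts on the perfect complexes $\bE_J$ through a finite $\Lambda$-algebra. So localization at $\mathfrak n$ is given by an idempotent. By Theorem \ref{thm:B} b) for $\lambda_0$ modulo $p$, each $(\bE_J)_{\mathfrak n}\otimes^L\F_p$ is concentrated in degree $d$. Hence $(\bE_J)_{\mathfrak n}$ is a finite free $\Lambda_0$-module placed in degree $d$. This gives the filtration.

The regular dominant weights are Zariski dense in $\mathrm{Spec}\,\Lambda_0$. So Theorem \ref{thm:B} a) shows that inertia acts trivially on $\bH_w(\chi_w^{-1})$. Therefore $\bM_w$ is free and $\bM_w\ho W(\overline\F_p)=\bH_w(\chi_w^{-1})\ho W(\overline\F_p)$. In particular the formation of $\bD$ commutes with specialization to $R$ and to $\Z_p$. The two isomorphisms and their compatibilities now follow from Theorems \ref{thm:A} and \ref{thm:B} a).
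\end{proof}

Keep the hypotheses of Corollary \ref{cor:C}, and let $\mathcal W$ be the open polydisc attached to $\Lambda_0$. Then $\bM_w\otimes\cO(\mathcal W)$ is the module of analytic families of ordinary overconvergent classes at $\mathfrak n$. Let $\kappa$ be a point of $\mathcal W$. Consider the sheaf of cuspidal sections of $\omega^\kappa\otimes\Omega_X^{\ell(w)}$ over $\C_p$ that are integral for the lattices $\cL^+_\kappa$ and $\Omega^{\ell(w)}_{\cX}(\log D)$. Call $x\in\cM_w^{d-\ell(w)}(\kappa)$ \emph{integral} if for every $\epsilon>0$ there is an $m$ such that $p^\epsilon x$ is the ordinary projection of the image of a class with coefficients in this sheaf.

\begin{proposition}\label{prop:families}
A family that is integral at every point of $\mathcal W$ lies in $\bM_w$. If a $\Lambda_0$-module of such families surjects onto $(L^{d-\ell(w)}_{w,\lambda})_{\mathfrak n}$ for one regular dominant weight $\lambda$ of $\Lambda_0$, then it equals $\bM_w$.
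\end{proposition}

\begin{proof}
Put $i=\ell(w)$. By the proof of Proposition \ref{prop:estimate}, cup product with $\varpi^i\mathsf c^i/i!$ maps the cohomology of the sheaf just defined to that of $K(\kappa)$. So in a basis of $\bM_w$ the coordinates of the family are power series over $\Q_p$, bounded on $\mathcal W$ by $p^{i/(p-1)}<p$. Their coefficients therefore lie in $\Z_p$. The second claim follows from Nakayama's lemma.
\end{proof}

\section{Appendix: Ordinary parts.}

Let $R^+$ be a $p$-adically complete ring. Below, $q$ always denotes a polynomial over $R^+$ with $q(0)=1$. For an $R^+[U]$-module $H$, let $H^\ord$ be the submodule of elements killed by some $q(U)$. We say that $H$ \emph{decomposes} if $H=H^\ord\oplus H'$, where one $q(U)$ kills $H^\ord$ and every $q(U)$ is bijective on $H'$. We then write $e$ for the projection onto $H^\ord$. The same definitions apply to almost modules.

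For finite $\Z_p$-modules this is Hida's decomposition. For finite dimensional $\Q_p$-vector spaces, $H^\ord$ is the part of slope $\le0$. A finitely generated $R^+$-module on which $U$ is bijective is killed by some $q(U)$, by the Cayley--Hamilton theorem for $U^{-1}$.

\begin{lemma}\label{lem:ord}
a) Modules that decompose are stable under kernels, cokernels and extensions, and $H\mapsto H^\ord$ is exact on them.

b) Let $K$ be a derived $p$-complete complex of $R^+\ho\OC$-modules with an operator $U$. Suppose that each $H^n(K^\circ)$ is almost killed by some $q(U)$. Then the almost module $H^n(K)$ decomposes, with ordinary part $H^n(K^\circ)$.
\end{lemma}

\begin{proof}
If $q(U)$ kills one module and is bijective on another, there are no nonzero homomorphisms or extensions between them, in either direction. This gives a). For b), the fibre of $K\to K^\circ$ is derived $p$-complete, and $U$ is locally nilpotent on its cohomology modulo $p$. So every $q(U)$ is invertible on the fibre. Now apply a) to the long exact sequence.
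\end{proof}

\begin{lemma}\label{lem:finite}
Let $H$ be an $\OC/p$-module with an operator $U$ such that $U^2H$ is almost finitely generated. Then $H[U^{-1}]$ is almost finitely generated.
\end{lemma}

\begin{proof}
Let $H_0$ be the image of $U^2H$ in $H[U^{-1}]$. It is almost finitely generated, and $U$ acts injectively on it. For $\epsilon>0$ the module $p^\epsilon H_0$ lies in a finitely generated torsion module, so it has finite normalized length. By additivity of length, the injective map $U$ is almost surjective on $p^\epsilon H_0$. As $\epsilon$ is arbitrary, $UH_0\simeq H_0$. Hence $H[U^{-1}]=\bigcup_kU^{-k}H_0\simeq H_0$.
\end{proof}

\end{document}
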